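\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{hypT}{\sc Hypothesis (T)}
\newtheorem*{hypN}{\sc Hypothesis (N)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sK}{\mathsf K}
\newcommand{\sP}{\mathsf P}
\newcommand{\sN}{\mathsf N}
\newcommand{\sC}{\mathsf C}
\newcommand{\sM}{\mathsf M}
\newcommand{\sR}{\mathsf R}
\newcommand{\sd}{\mathsf d}
\newcommand{\one}{\mathbf 1}
\newcommand{\sn}[1]{\langle\!\langle #1\rangle\!\rangle}
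\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\mass}{mass}

\title[Critical stochastic heat flow for RWRE]{The critical stochastic heat flow in three-dimensional ballistic random walk in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a nearest-neighbor random walk on $\Z^3$ in a static, i.i.d., uniformly elliptic environment under Sznitman's condition (T). Its quenched transversal deviation probabilities over $n$ levels, summed over diffusive windows, are self-averaging up to a critical deviation of order $n/\sqrt{\log n}$. At the critical deviation they converge to the critical two-dimensional stochastic heat flow. The critical constant is determined by the variance of the quenched mean, which we show is asymptotic to a positive multiple of $\log n$.
\end{abstract}

\maketitle

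\section{Introduction and main result}

This paper finds the scaling limit of the quenched deviation probabilities of a ballistic random walk in random environment (RWRE) on $\Z^3$, on the scale where the randomness of the environment starts to be felt. The law of the environment is fixed, and its disorder need not be weak.

An environment $\w=(\w_a)_{a\in\Z^3}$ assigns to each site a probability vector $(\w_{a,z})_{|z|=1}$ on the six unit steps. Under $\P$ these vectors are i.i.d.\ and uniformly elliptic: $\w_{a,z}\ge\kappa>0$. Given $\w$, the walk $X_n$ jumps from $b$ to $b+z$ with probability $\w_{b,z}$. Started at $a$, it has the \emph{quenched} law $P_a^\w$ and the \emph{averaged} law $P_a=\E P^\w_a$.

Write sites as $(k,x)$, with \emph{level} $k\in\Z$ and transversal position $x\in\Z^2$. Let $T_k$ be the hitting time of level $k$, and write $X_{T_k}=(k,Y_k)$. A level $k$ above the starting level is a \emph{regeneration level} if the walk never goes below $k$ after time $T_k$. Let $\tau_1$ be the hitting time of the first such level. We assume Sznitman's condition \cite{S01}.

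\begin{hypT}
$P_0\{X_n\cdot e_1\to\infty\}=1$, and $E_0\exp(c\max_{n\le\tau_1}|X_n|)<\infty$ for some $c>0$.
\end{hypT}

The function $\psi(\lambda)=\lim t^{-1}\log E_0e^{\lambda\cdot Y_t}$ is then analytic near the origin of $\R^2$. Put $m=\nabla\psi(0)$, and let $\Sigma$ be the positive definite Hessian of $\psi$ at $0$. The velocity of the walk is parallel to $(1,m)$. Fix a unit vector $e\in\R^2$ and let $w=(-m\cdot e,e)\in\R^3$, a vector orthogonal to the velocity.

\begin{hypN}
$\P\{\sum_z\w_{0,z}\,z\cdot w\ne0\}>0$.
\end{hypN}

For small $\theta\ge0$ let $\lambda=\theta e$ and $u=\nabla\psi(\lambda)$, and define the tilted quenched hitting kernel
\[
Q_{s,t}(x,y)=P^\w_{(s,x)}\{Y_t=y\}\,e^{\lambda\cdot(y-x)-(t-s)\psi(\lambda)} .
\]
Its average is close to a heat kernel centered at $y-x=(t-s)u$. So $Q$ compares the quenched and averaged probabilities of a deviation of about $\theta(t-s)\Sigma e$ from the typical path. For $\varphi,\chi\in C_c^\infty(\R^2)$ and real $s<t$ set
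\[
Z^{\theta,n}_{s,t}(\varphi,\chi)=\frac1{n\sqrt{\det\Sigma}}\sum_{x,y}
\varphi\Bigl(\frac{\Sigma^{-1/2}(x-nsu)}{\sqrt n}\Bigr)\,Q_{[ns],[nt]}(x,y)\,
\chi\Bigl(\frac{\Sigma^{-1/2}(y-ntu)}{\sqrt n}\Bigr).
\]

Let $\cZ^\alpha=(\cZ^\alpha_{s,t})_{s<t}$, $\alpha\in\R$, be the \emph{critical two-dimensional stochastic heat flow} of Caravenna, Sun and Zygouras \cite{CSZ23}. This is a family of random measures on $\R^2\times\R^2$ which serves as the solution of the planar heat equation with multiplicative space-time white noise. We normalize it so that its mean is the standard heat kernel $G_{t-s}$. Its definition is recalled in Theorem \ref{CSZ}.

\begin{theorem}\label{main}
Assume {\rm(T)} and {\rm(N)}. Then the limit
\begin{equation}\label{gamma}
\gamma^2=\lim_{n\to\infty}\frac1n\sum_{x\in\Z^2}\Cov\bigl(E^\w_{(0,0)}[e\cdot Y_n],\,E^\w_{(0,x)}[e\cdot Y_n]\bigr)
\end{equation}
exists and is positive and finite. There is a scale $\xi(\theta)$ with
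\begin{equation}\label{xi}
\lim_{\theta\searrow0}\theta^2\log\xi(\theta)=\frac{4\pi\sqrt{\det\Sigma}}{\gamma^2}
\end{equation}
such that the following holds as $\theta\searrow0$ and $n\to\infty$.
\begin{enumerate}
\item[(a)] If $n/\xi(\theta)\to e^\alpha$, then the variables $Z^{\theta,n}_{s,t}(\varphi,\chi)$ converge in distribution to $\cZ^\alpha_{s,t}(\varphi\otimes\chi)$, jointly for any finite number of choices of $(s,t,\varphi,\chi)$.
\item[(b)] If $n/\xi(\theta)\to0$, then $Z^{\theta,n}_{s,t}(\varphi,\chi)\to\iint\varphi(x)G_{t-s}(x,y)\chi(y)\,dx\,dy$ in probability.
\end{enumerate}
\end{theorem}

Thus the critical deviation $\theta n$ has order $n/\sqrt{\log n}$. The same constant $\gamma$ governs the quenched mean.

\begin{theorem}\label{mean}
Under {\rm(T)} and {\rm(N)}, as $n\to\infty$,
\[
\Var\bigl(E_0^\w[e\cdot Y_n]\bigr)\sim\frac{\gamma^2}{4\pi\sqrt{\det\Sigma}}\,\log n .
\]
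\end{theorem}

Some comments on the hypotheses are in order. If condition (T) holds in one direction, it holds in every direction that makes an acute angle with the velocity \cite{S02}. So the choice of $e_1$ costs nothing. Condition (T) gives $\tau_1$ all moments \cite{S01}. Conversely, by \cite{BDR,GR}, it follows from the moment hypothesis under which Rassoul-Agha and Sepp\"al\"ainen \cite{RS} proved the quenched invariance principle. Hypothesis (N) holds for every $e$ if the possible local drifts span $\R^3$. It cannot be dropped: when it fails, $X_n\cdot w$ is a quenched martingale and $\gamma=0$.

We do not treat the regime $n/\xi(\theta)\to\infty$. The scale $\xi(\theta)$ is defined by a renormalization procedure, and we compute only the leading order of its logarithm.

Three lines of earlier work lead to these results.

(i) For static ballistic RWRE the quenched invariance principle comes from bounding the variance of quenched averages by the intersections of two walks; see \cite{BS,RS,BZ} and recently \cite{Sc}. Peretz \cite{Pe} obtained local limit estimates in dimensions two and three. At the end of Section 2 of \cite{RS} it is predicted that the variance of the quenched mean has order $\log n$ in dimension three. Theorem \ref{mean} confirms this for the hitting position and gives the constant. At the level of large deviations, the quenched and averaged rate functions agree near the velocity in dimensions four and higher \cite{Y}. They differ for a class of walks in dimensions two and three \cite{YZ}. Theorem \ref{main} describes how this difference first appears in dimension three.

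(ii) More is known when the environment is resampled at every time step. In one space dimension, moderate deviations then lead to the KPZ equation \cite{BLD,Pa}. The result closest to ours is by Drillick and Parekh \cite{DP}. In two space dimensions they prove Gaussian fluctuations below the critical scale $n/\sqrt{\log n}$. Our walk is static and can backtrack, and we work at the critical scale itself.

(iii) The critical window of the planar stochastic heat equation was found by Bertini and Cancrini \cite{BC}. The flow $\cZ^\alpha$ was constructed in \cite{CSZ23} from directed polymers whose disorder is tuned to zero, and Tsai \cite{T} characterized it by its moments. To our knowledge it has not previously been derived from a walk in a static environment.

The proof borrows several ideas. Martingale decompositions over the environment were used in \cite{BS,RS}, and we take the intersection bound of \cite{RS} as an input. Irreducible pieces are used as in \cite{IV}. Moments are treated as operators on $L^2$, as in \cite{GQT}. The final comparison is a Lindeberg exchange, as in \cite{CSZ23,T}. What we add is a sharp overlap bound for the tilted walk, an approximation by independent slabs that survives the critical window, and a renormalization argument that replaces explicit moment formulas.

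\section{Preliminaries for the proof}

We write $A\lesssim B$ for $A\le CB$. The constants $C,c$ may depend on $\P$ and on the order of the moments under discussion, and $\theta$ is assumed small in terms of that order. The $L^p(\P)$ norm is $\|\cdot\|_p$, and $|\cdot|_p$ is the norm of $\ell^p(\Z^2)$. Let $\cF_k$ be generated by the environment at levels $<k$, and put
\[
\partial_kX=\E[X|\cF_{k+1}]-\E[X|\cF_k].
\]

Consider a finite path from $(s,x)$ that ends on its first visit to level $t>s$, at the site $(t,y)$. Its \emph{weight} is its quenched probability times $e^{\lambda\cdot(y-x)-(t-s)\psi(\lambda)}$. It has a \emph{cut} at level $j$ if it does not go below $j$ after first reaching $j$. For sites $a,b$ on levels $s<t$, let $I^0(a,b)$ be the total weight of such paths from $a$ to $b$ with no cut in $(s,t)$. Let $I(a,b)$ be the part of $I^0(a,b)$ from paths that stay at levels $\ge s$. We call these paths \emph{pieces}. The kernel $B=\sum_{j\ge0}I^j$, with the identity as the term $j=0$, is the weight of all paths that stay at or above their starting level. Splitting at the first cut writes $Q$ as the product of $I^0$ and $B$. Successive pieces use disjoint sets of levels.

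Let $\bar P$ be $P_0$ conditioned on never going below level $0$. The regeneration slabs after the first are i.i.d., and are distributed like the first slab under $\bar P$ \cite{SZ}. Write $X_{\tau_1}=(\ell,\eta)$. Then $\psi$ solves $\bar Ee^{\lambda\cdot\eta-\psi(\lambda)\ell}=1$. Hence $f(b)=\E I(0,b)$ is a probability distribution with exponential moments, and $U(b)=\E B(0,b)$ is its renewal measure. Let $\mu$ be the mean level under $f$.

We need three standard consequences of renewal theory. First, for complex $z$ near $0$,
\begin{equation}\label{renew}
\bar Ee^{z\cdot Y_n}=c(z)e^{n\psi(z)}+O(|z|e^{-cn}),
\end{equation}
with $c(z)$ analytic and $c(0)=1$. Moreover $|\bar Ee^{(\lambda+i\zeta)\cdot Y_n}|\lesssim e^{n\psi(\lambda)-cn|\zeta|^2}$ for $\zeta\in[-\pi,\pi]^2$. Indeed, the generating function in $n$ has denominator $1-\bar E[s^\ell e^{z\cdot\eta}]$. By ellipticity $\bar P\{\ell=1,\eta=y\}>0$ for all $y$. So for $z=i\zeta$ the only zero with $|s|\le1$ is the simple zero $s=1$ at $\zeta=0$. Now perturb in $z$ and take the residue.

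Second, the same argument for $U$, followed by Fourier inversion along a contour shifted by $O(t^{-1/2})$, gives for every $A$ and all large $t$
\begin{equation}\label{llt}
|\mu U(t,y)-p_t(y)|\le C_A\,t^{-3/2}e^{-A|y-tu|/\sqrt t}.
\end{equation}
Here $p_t$ is the Gaussian density with mean $tu$ and covariance $t\operatorname{Hess}\psi(\lambda)$. Convolving with $\E I^0$ gives the corresponding local limit theorem for $\E Q$, whose total mass is $1+O(\theta)$.

Third, by exponential Chebyshev, the expected weight of the paths from $0$ to level $t$ that go further than $r$ from the line $\{(k,ku)\}$ is at most
\begin{equation}\label{tube}
Ct\exp(-c\min\{r^2/t,\,r\}).
\end{equation}
All three statements are uniform in small $\theta$.

The limit will be identified by comparison with a directed polymer. Let $S$ be simple random walk on $\Z^2$. Give the points of the even space-time lattice i.i.d.\ weights $e^{\beta\mathcal N-\beta^2/2}$, with $\mathcal N$ standard normal, and form the point-to-point partition functions.

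\begin{theorem}[\cite{CSZ19,CSZ23}]\label{CSZ}
Let $N\to\infty$ and
\[
e^{\beta^2}-1=\Bigl(1+\frac{\alpha+o(1)}{\log N}\Bigr)\Big/\sum_{j\le N}P\{S_{2j}=0\}.
\]
Rescale the partition functions diffusively by $N$, so that their mean tends to the standard heat kernel. Then they converge in finite-dimensional distributions, as random measures, to $\cZ^\alpha$. Diffusive rescaling by a time factor $a$ turns $\cZ^\alpha$ into $\cZ^{\alpha+\log a}$. The variance per unit area of the rescaled total mass over the time interval $[0,1]$ converges to a number $\mathsf v(\alpha)$. The function $\mathsf v$ is a continuous increasing bijection from $\R$ to $(0,\infty)$.
\end{theorem}

By the chaos expansion, the variance per site of the total mass over $T$ steps has the form $\sum_{s\le T}\sum_{j\le T-s}u_j$ with $u_j\ge0$. Divided by $T$, it is therefore nondecreasing in $T$.

The proof proceeds in four stages.

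(i) Sections \ref{basic} and \ref{overlap} bound the overlap of the tilted quenched law in every $L^p$, as long as $\theta^2\log n$ is small. They use the fact that the walk conserves mass. Because of this, each martingale increment carries a factor $\theta$ or a gradient.

(ii) Section \ref{density} computes the strength $\gamma\theta$ of the noise and proves Theorem \ref{mean}. The positivity of $\gamma$ is shown in Appendix \ref{positive}.

(iii) Section \ref{slabs} averages out the environment in a sparse family of thin layers. This produces a product of independent kernels with weak noise. Appendix \ref{RG} shows that the large-scale behavior of any such product depends on one parameter only.

(iv) Section \ref{final} shows that the averaging is harmless up to the critical scale, and completes the proof.

\section{Basic estimates for the tilted walk}\label{basic}

Fix a finitely supported $\varphi\ge0$ on $\Z^2$, a level $t\ge1$ and $\zeta\in[-\pi,\pi]^2$. Put $z=\lambda+i\zeta$ and
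\[
\nu_k(y)=\sum_x\varphi(x)Q_{0,k}(x,y),\qquad V_t(\zeta)=\sum_y\nu_t(y)e^{i\zeta\cdot y},\qquad
W(k,y)=\sum_{y'}Q_{k,t}(y,y')e^{i\zeta\cdot(y'-y)}.
\]
Everything in this section also applies to the \emph{killed} walk, for which all paths are required to stay at levels $\ge0$. In both cases
\begin{equation}\label{incr}
\partial_kV_t(\zeta)=\sum_y\nu_k(y)e^{i\zeta\cdot y}\,\partial_kW(k,y),\qquad 0\le k<t.
\end{equation}
Let $a_k=|z|e^{-c|\zeta|^2(t-k)}$. For the killed walk replace $|z|$ by $|z|+e^{-ck}$. For a walk started at $(k,y)$, let $R$ be its largest $\ell^\infty$ distance from $(k,y)$ up to time $\tau_1$.

\begin{lemma}\label{local}
We have $\partial_kW(k,y)=\sum_{r\ge1}\Delta_r(k,y)$. Here $\Delta_r(k,y)$ depends only on sites within distance $r$ of $(k,y)$, is $\cF_{k+1}$-measurable, and satisfies
\[
\E[\Delta_r|\cF_k]=0,\qquad \|\Delta_r\|_q\le C_q\,a_ke^{-cr}.
\]
The variable $\E[W(0,y)|\cF_0]-\E W(0,y)$ has a decomposition into centered local terms with the same bounds. Finally, $|\E W(0,y)|\lesssim e^{-c|\zeta|^2t}$.
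\end{lemma}

\begin{proof}
Let $n=t-k$ and $\hat u_n=\bar Ee^{z\cdot Y_n-n\psi(\lambda)}$. Let $(\ell,\eta)$ be the displacement of the walk at time $\tau_1$. Put
\[
\Phi=e^{z\cdot\eta-\ell\psi(\lambda)}\hat u_{n-\ell}\quad\text{if }\ell\le n,\qquad
\Phi=e^{z\cdot(Y_t-y)-n\psi(\lambda)}\quad\text{if }\ell>n.
\]
Set $\Phi=0$ if the walk is killed. After regenerating, the walk uses only levels that are independent of $\cF_{k+1}$ and of those it used before. Hence $\E[W(k,y)|\cF_{k+1}]=\E[E^\w_{(k,y)}\Phi\,|\cF_{k+1}]$.

By \eqref{renew}, for any $\e>0$ and for small enough $\theta$ and $c$,
\[
|\Phi-\hat u_n|\le C_\e\,\bigl(|z|+\one\{\text{killed}\}\bigr)\,e^{-c|\zeta|^2n}\,e^{\e R}.
\]
Killing forces $R>k$. Define $\Delta_r=\partial_kE^\w_{(k,y)}[\Phi-\hat u_n;\,R=r]$. These terms sum to $\partial_kW$ because $\hat u_n$ is constant.

The probability of not backtracking after the regeneration averages to a constant. What remains involves only paths within distance $r$, so $\Delta_r$ is local. A quenched probability is at most $1$, so $\|P^\w\{R=r\}\|_q\le P_0\{R=r\}^{1/q}\lesssim e^{-cr/q}$. Taking $\e$ small gives the bound. The last two assertions follow from the same representation.
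\end{proof}

We record the first-order term at $\zeta=0$. Let
\[
\Delta'_r(k,y)=\partial_kE^\w_{(k,y)}[(X_{\tau_1}-X_0)\cdot w;\,R=r],\qquad \Delta'=\sum_r\Delta'_r .
\]
Then $|\Delta'_r|\lesssim r$ and $\|\Delta'_r\|_q\lesssim e^{-cr}$. Expanding $\Phi$ by \eqref{renew} gives
\begin{equation}\label{first}
|\Delta_r-\theta\Delta'_r|\le C_r\,\theta\,(\theta+e^{-c(t-k)})\qquad(\zeta=0,\ r\le k).
\end{equation}
Differentiating \eqref{renew} at $z=0$ shows that $\bar E[X_{T_n}\cdot w]$ converges exponentially fast, and hence so does $E_0[X_{T_n}\cdot w]$. The proof of Lemma \ref{local} therefore also decomposes $\partial_kE^\w_{(k,y)}[X_{T_t}\cdot w]$ into local terms. These are bounded by $Cr$ and lie within $Ce^{-c(r+t-k)}$ of $\Delta'_r$ in $L^q$.

The variables $\nu_k$ and $\Delta_r$ are correlated because the walk can backtrack. The next lemma separates them.

\begin{lemma}\label{cut}
Let $0\le j_0\le k$ and $r=k-j_0$. Then
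\[
\nu_k(y)=\sum_{j=0}^{j_0}\sum_{y'}\nu_j(y')L_j(y',y).
\]
The random kernels $L_j$ are translation invariant in law and satisfy $0\le L_j\le Q_{j,k}$. For $j\ge1$, $L_j$ depends only on levels $\ge j$. Furthermore
\begin{equation}\label{Lbound}
\sum_{j\le j_0}e^{c(j_0-j)}\sum_{y'}\|L_j(y',y)\|_q\le C_q(r+1)^2e^{C\theta r}.
\end{equation}
\end{lemma}

\begin{proof}
Split each path at its last cut $j\in[1,j_0]$, taking $j=0$ if there is none. Let $L_j$ be the weight of the second part. That part has no regeneration level in $(j,j_0]$, an event of averaged probability at most $Ce^{-c(j_0-j)}$. By \eqref{tube} with $\theta=0$, a displacement $|y-y'|\ge C(k-j)$ has averaged probability at most $Ce^{-c|y-y'|}$. The tilt factor is at most $e^{C\theta(|y-y'|+k-j)}$. Bound the $L^q$ norm of a quenched probability by the $q$th root of its mean, and sum.
\end{proof}

\begin{lemma}\label{mart}
For $p\ge2$,
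\[
\|\partial_kV_t(\zeta)\|_p\lesssim a_k\sum_{j\le k}e^{-c(k-j)}\bigl\||\nu_j|_2\bigr\|_p,\qquad
\|\E[V_t|\cF_0]-\E V_t\|_p\lesssim a_0|\varphi|_2 .
\]
\end{lemma}

\begin{proof}
Given $\cF_k$, the variables $\Delta_r(k,y)$ with $y$ in one residue class modulo $2r+1$ are independent and centered. So for $\cF_k$-measurable $b$ the Marcinkiewicz--Zygmund inequality gives
\begin{equation}\label{MZ}
\Bigl\|\sum_yb(y)\Delta_r(k,y)\Bigr\|_p\lesssim r^2\bigl\||b\,\Delta_r|_2\bigr\|_p .
\end{equation}
Apply Lemma \ref{cut} with $j_0=(k-r)^+$. The pair $(L_j,\Delta_r)$ is independent of $\nu_j$. By Minkowski's and H\"older's inequalities,
\begin{equation}\label{dec}
\bigl\||\nu_k\Delta_r|_2\bigr\|_p\le\sum_{j\le j_0}\bigl\||\nu_j|_2\bigr\|_p\sum_v\|L_j(0,v)\|_{2p}\|\Delta_r\|_{2p}
\lesssim a_ke^{-cr}\sum_{j\le k}e^{-c(k-j)}\bigl\||\nu_j|_2\bigr\|_p .
\end{equation}
Sum over $r$ in \eqref{incr}. The second bound needs only the analogue of \eqref{MZ}.
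\end{proof}

\section{Bound on the overlap}\label{overlap}

In this section $\varphi=\one_{\{0\}}$, and $\lambda$ may point in any direction. Let $o_k=\E|\nu_k|_2^2$ at $\theta=0$. This is the probability that two independent walks in a common environment first reach level $k$ at the same site. By \cite[(7.1)]{RS}, the expected number of common sites in their first $n$ steps is $O(n^{1-c})$ for some $c>0$. The hypotheses of \cite{RS} follow from (T) and ellipticity. Since $\tau_1$ has all moments, $P_0\{T_n>Cn\}\le C/n$ for large $C$. Thus for some $c_0\in(0,1)$
\begin{equation}\label{RS}
\sum_{k\le n}o_k\lesssim n^{1-c_0}.
\end{equation}
We improve this to the optimal order, in all moments and under the tilt.

\begin{proposition}\label{over}
For each $p\ge2$ there is $c_p>0$ such that
\[
O_t:=\bigl\||\nu_t|_2\bigr\|_p^2\le\frac{C_p}{t+1}\qquad\text{whenever }\theta^2\log(t+2)\le c_p .
\]
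\end{proposition}

\begin{proof}
Let $H$ be a large integer and assume $\theta H\le1$. Implicit constants in this proof do not depend on $H$. Put $a=c_0/(10p)$ and $s=H^{1/2+a}$. For $t<4H$ we have $O_t\lesssim1$ by \eqref{Lbound}. Let $t\ge4H$ and $b=\max_{j<t}(j+1)O_j$.

\emph{Step 1: mass in squares.} By Burkholder's inequality and Lemma \ref{mart}, for $j\le t$,
\begin{equation}\label{Vj}
\|V_j(\zeta)\|_p^2\lesssim e^{-c|\zeta|^2j}+b\,(\theta^2+|\zeta|^2)\sum_{k<j}\frac{e^{-c|\zeta|^2(j-k)}}{k+1}.
\end{equation}
Partition $\Z^2$ into squares $S$ of side $s$. For any $\nu\ge0$,
\[
\sum_S\nu(S)^2\lesssim s^2\int_{|\zeta|_\infty\le1/s}|\hat\nu(\zeta)|^2\,d\zeta .
\]
To see this, insert the weight $\prod_i(1-s|\zeta_i|)$ in the integral. Its Fourier transform is nonnegative, and is at least $cs^{-2}$ at distances up to $s$. Since $s^2\ge H$, integrating \eqref{Vj} gives
\begin{align}
\Bigl\|\sum_S\nu_j(S)^2\Bigr\|_{p/2}
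&\lesssim \frac{s^2}{j+H}+s^2b\sum_{k<j}\frac1{k+1}\Bigl(\frac{\theta^2}{j-k+H}+\frac1{(j-k+H)^2}\Bigr)\notag\\
&\lesssim\frac{s^2}{j+H}\Bigl[1+b\Bigl(\theta^2\log t+\frac{\log H}H\Bigr)\Bigr].\label{squares}
\end{align}

\emph{Step 2: spreading within squares.} By \eqref{RS} and Jensen's inequality there is $h\in[H,2H]$ with
\[
\sum_{h\le n\le h+H^a}o_n^{1/p}\lesssim H^{a-c_0/p}.
\]
Apply Lemma \ref{cut} with $k=t$ and $j_0=t-h$. Call a term $L_j(y',y)$ \emph{near} if $j_0-j\le H^a$ and $|y-y'-m(t-j)|\le s$. By \eqref{tube}, the other terms contribute at most $e^{-H^c}$ to the left side of \eqref{Lbound}, for large $H$. As in \eqref{dec}, they contribute $O(e^{-H^c}\sqrt{b/t})$ to $O_t^{1/2}$.

For the near terms the tilt factor is bounded. The contributions of different source squares have supports with bounded overlap. By convexity,
\[
\Bigl|\sum_{y'}\nu_j(y')L_j^{\rm near}(y',\cdot)\Bigr|_2^2
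\lesssim\sum_S\nu_j(S)\sum_{y'\in S}\nu_j(y')\,|L_j^{\rm near}(y',\cdot)|_2^2 .
\]
The kernel $L_j$ is independent of $\nu_j$. A probability vector has $\ell^2$ norm at most $1$, so $\E|L_j^{\rm near}(y',\cdot)|_2^p\lesssim o_{t-j}$. Hence the $L^{p/2}$ norm of the last display is at most $Co_{t-j}^{2/p}$ times the left side of \eqref{squares}. Summing over $j$, we obtain
\[
(t+1)O_t\lesssim H^{4a-2c_0/p}\bigl[H+b\,(H\theta^2\log t+\log H)\bigr]+b\,e^{-H^c}.
\]
The exponent $4a-2c_0/p$ is negative. Choose $H$ large, and then $c_p$ small. This gives $(t+1)O_t\le CH+b/2$, and induction on $t$ finishes the proof.
\end{proof}

The killed walk has smaller weights, so it obeys the same bound. By Lemma \ref{mart}, in both cases,
\begin{equation}\label{Vvar}
\|\partial_kV_t(\zeta)\|_p^2\lesssim\frac{a_k^2}{k+1},\qquad
\|V_t(\zeta)-\E V_t(\zeta)\|_p^2\lesssim\sum_{k<t}\frac{a_k^2}{k+1}.
\end{equation}
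Taking $\zeta=0$ shows that $\||\nu_t|_1\|_p\lesssim1$.

Let $\rho_t(y)=\sum_xQ_{0,t}(x,y)$. After decreasing $c_2$, we also have
\begin{equation}\label{rho}
\E\rho_t(y)^2\lesssim1 .
\end{equation}
Indeed, apply Proposition \ref{over} with the tilts $\lambda\pm c(t+1)^{-1/2}e_i$, $i=1,2$. This gives $\sum_y e^{c|y-tu|/\sqrt{t+1}}\,\E\nu_t(y)^2\lesssim1/(t+1)$. Now use the Schwarz inequality and translation invariance.

Finally, any nonnegative random kernel $A$ that is translation invariant in law satisfies
\begin{equation}\label{schur}
\sum_y\E\Bigl(\sum_x\varphi(x)A(x,y)\Bigr)^2\le|\varphi|_2^2\;\E\Bigl(\sum_xA(x,0)\Bigr)^2 .
\end{equation}
This follows from $2\varphi(x)\varphi(x')\le\varphi(x)^2+\varphi(x')^2$.

\section{Invariant density and strength of the noise}\label{density}

In this section $\rho_k(y)$ denotes either the quantity in \eqref{rho} or its killed version $\mu\sum_xB((0,x),(k,y))$. In both cases $\E\rho_k\to1$ as $\theta\to0$ and $k\to\infty$.

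\begin{lemma}\label{dens}
There is a stationary field $\rho_\infty(k,y)$, with $\rho_\infty(k,\cdot)$ being $\cF_k$-measurable, such that $\|\rho_k(y)-\rho_\infty(k,y)\|_2\to0$ as $\theta\to0$, $k\to\infty$ and $\theta^2\log k\to0$. For $\theta=0$ and the walk without killing, the error is $O(k^{-1/3})$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{mart} with $p=2$, $t=j$ and $\varphi=\one_\Lambda$, and use \eqref{rho} and \eqref{schur}. Let the square $\Lambda$ increase to $\Z^2$. It follows that the spectral density of the field $\rho_j(\cdot)$ is at most $C\sum_{k<j}a_k^2\lesssim1+\theta^2\min\{j,|\zeta|^{-2}\}$. Hence, for deterministic $b$,
\[
\Var\Bigl(\sum_yb(y)\rho_j(y)\Bigr)\lesssim|b|_2^2+\theta^2\log(j+2)\,|b|_1^2 .
\]
Use Lemma \ref{cut} with $j_0=k-\ell$, where $2\le\ell\le\theta^{-1}$, and replace each $\rho_j$ by its mean. The kernel $L_j$ is independent of $\rho_j$. Proposition \ref{over} gives $\E|L_j(\cdot,y)|_2^2\lesssim1/\ell$, and \eqref{Lbound} gives exponential decay in $j_0-j$. So the $L^2$ error of the replacement is at most
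\[
C\ell^{-1/3}+C\ell^2(\theta^2\log k)^{1/2}.
\]
Fix $\ell$. By \eqref{Lbound} and dominated convergence, the expression that remains approaches
\[
\rho^{[\ell]}(k,y)=\sum_{-\infty<j\le k-\ell}\ \sum_{y'}L_j(y',y),
\]
computed at $\theta=0$ with paths that stay at levels $\ge j$. At $\theta=0$ without killing we have $\E\rho_j=1$, and this last error is $O(\ell^2e^{-c(k-\ell)})$. Thus $\rho^{[\ell]}$ is Cauchy in $L^2$, and its limit $\rho_\infty$ has the stated properties. For the rate, take $\ell=[k/2]$.
\end{proof}

For a stationary field $X$ on $\Z^2$ define the seminorm
\[
\sn X^2=\limsup_{\Lambda\nearrow\Z^2}|\Lambda|^{-1}\Var\Bigl(\sum_{y\in\Lambda}X(y)\Bigr).
\]
Let $\Xi_k(y)=\rho_\infty(k,y)\Delta'(k,y)$ and $\gamma=\sn{\Xi_k}$. We check below that this agrees with \eqref{gamma}. The argument for \eqref{dec}, with \eqref{rho}, gives
\begin{equation}\label{tails}
\|\rho_k\Delta_r\|_2\lesssim a_ke^{-cr},\qquad \|\rho_\infty\Delta'_r\|_2\lesssim e^{-cr}.
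\end{equation}
By \eqref{MZ}, the field $\Xi_k$ has summable covariances and $\gamma<\infty$.

\begin{lemma}\label{noise}
Let $W_t(x)=\mu\sum_yB((0,x),(t,y))$. As $\theta\to0$ with $\theta^2\log t\to0$, we have $\sn{\partial_kW_t}\lesssim\theta$ for $k\ge\theta^{-1}$. If also $t-k\to\infty$, then $\sn{\partial_kW_t-\theta\,\Xi_k}=o(\theta)$. Furthermore,
\begin{equation}\label{Vn}
\sn{E^\w_{(0,\cdot)}[X_{T_n}\cdot w]}^2=\gamma^2n+O(n^{3/4}).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{incr}, the sums over $\Lambda$ of $\partial_kW_t$ and of $\sum_r\rho_k\Delta_r$ differ by a boundary term whose variance is $o(|\Lambda|)$. For fixed $r$, Lemma \ref{dens} and \eqref{first} show that $\|\rho_k\Delta_r-\theta\rho_\infty\Delta'_r\|_2=o(\theta)$. Large $r$ are controlled by \eqref{MZ} and \eqref{tails}. This proves the assertions about $W_t$.

For \eqref{Vn}, use the decomposition described after \eqref{first} and the rate in Lemma \ref{dens}. The increment at level $k$ is then within $C(k+1)^{-1/4}+Ce^{-c(n-k)}$ of $\Xi_k$ in the seminorm. The increments are orthogonal, and the levels below $0$ contribute $O(1)$.
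\end{proof}

By \eqref{tube} the sum in \eqref{gamma} converges absolutely, and it equals the left side of \eqref{Vn}. So the limit \eqref{gamma} exists. Appendix \ref{positive} shows that it is positive.

\begin{proof}[Proof of Theorem \ref{mean}]
Take $\theta=0$ and $\varphi=\one_{\{0\}}$. We first show that
\begin{equation}\label{pointdens}
\sum_y\E|\nu_k(y)-p_k(y)\rho_\infty(k,y)|^2=o(1/k).
\end{equation}
By \eqref{Vvar}, $\Var V_j(\zeta)\lesssim (j+1)^{-1}+|\zeta|^2e^{-c|\zeta|^2j}\log(j+2)$. Use Lemma \ref{cut} with $j_0=k-\ell$, and replace $\nu_j$ by $\E\nu_j$. By Plancherel's identity, the sum over $y$ of the mean square errors in term $j$ is
\[
\int\Var V_j(\zeta)\;\E\Bigl|\sum_{y'}L_j(y',0)e^{-i\zeta\cdot y'}\Bigr|^2\frac{d\zeta}{(2\pi)^2}
\lesssim\frac{\E|L_j(\cdot,0)|_2^2}{j+1}+\frac{\log (j+2)}{(j+1)^2}\,\E|L_j(\cdot,0)|_1^2 .
\]
As in Lemma \ref{dens}, the total for fixed $\ell$ is at most $(C\ell^{-2/3}+o(1))/k$. By the local limit theorem, $\E\nu_j(y')$ can then be replaced by $p_k(y)$ at a cost $o(1/k)$. This leaves $p_k\rho^{[\ell]}$, and \eqref{pointdens} follows on letting $\ell\to\infty$.

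By \eqref{MZ}, \eqref{dec} and Proposition \ref{over}, the increment $\partial_kE_0^\w[X_{T_n}\cdot w]$ has variance $O(1/(k+1))$. By \eqref{pointdens}, when $k$ and $n-k$ are large it is within $o(k^{-1/2})$ in $L^2$ of $\sum_yp_k(y)\Xi_k(y)$. The density $p_k$ varies slowly, so this sum has variance
\[
(\gamma^2+o(1))\sum_yp_k(y)^2=\frac{\gamma^2+o(1)}{4\pi k\sqrt{\det\Sigma}} .
\]
Summing over $k$ proves the theorem.
\end{proof}

\section{Reduction to independent slabs}\label{slabs}

Let $K=\lceil\theta^{-3}\rceil$ and $h=\lceil\theta^{-A}\rceil$. The constant $A\ge10$ is fixed in Section \ref{final}.

First we discard all pieces that go further than $K$ from their starting point. We multiply the weight of each remaining piece by a factor $1+O(e^{-cK})$ per level, chosen so that $f$ keeps total mass one. Primes denote the resulting quantities $I',B',Q',f',\mu',u'$. Estimates \eqref{llt} and \eqref{tube} remain valid for them, and $u'=u+O(e^{-cK})$. A union bound over the pieces gives
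\begin{equation}\label{trunc}
\E\sum_y|Q_{s,t}(x,y)-Q'_{s,t}(x,y)|\le e^{-cK}\qquad\text{for }t-s\le e^{C/\theta^2},
\end{equation}
and likewise for $B$.

Next we average over the environment in the \emph{layers} $[jh-2K,\,jh+2K)$, $j\in\Z$. A tilde denotes this average. The \emph{state} of a path at time $j$ is the site $(jh+r,y)$ of its first cut at a level $\ge jh$. Here $0\le r<K$. The piece that ends at this site lies inside a layer. So the averaged weight of going from state $a$ at time $j$ to state $a'$ at time $j+1$ is
\begin{equation}\label{kernel}
\sum_b\tilde B'(a,b)\,f'(a'-b),
\end{equation}
where $b$ runs over the sites with level in $[(j+1)h-K,(j+1)h)$. This weight depends only on the environment strictly between layers $j$ and $j+1$. Successive pieces use disjoint levels, so the averaged weight of a long path is exactly a product of these independent kernels.

Let $\pi(r)=f'(\text{level}>r)/\mu'$ be the stationary distribution of the overshoot $r$. At time $j$, associate with $y\in\Z^2$ the cell
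\[
(h\Sigma)^{-1/2}\bigl(y-jhu'+[0,1)^2\bigr)\subset\R^2 .
\]
Divide the cell into parts with relative areas $\pi(r)$, in the same way for all cells. Each state is now represented by a subset of $\R^2$. Let $\sK_j$ be the kernel on $\R^2$ obtained by dividing \eqref{kernel} by the area of the target set. By the definition of $\pi$,
\begin{equation}\label{convex}
\sK_j(a,a')=h\sqrt{\det\Sigma}\;\mu'\times\bigl(\text{a convex combination of }\tilde B'(a,b),\ |b-a'|_\infty\le K\bigr).
\end{equation}

The next proposition uses the terminology of Appendix \ref{RG}. The quantities $\e_0$ and $g_0$ defined there are the norm and the total mass of the covariance of one kernel.

\begin{proposition}\label{isflow}
The kernels $\sK_j$ form a flow with parameter $\eta\to0$ as $\theta\to0$. Moreover
\[
\e_0\le\theta^{2-o(1)},\qquad g_0=(1+o(1))\,\theta^2\gamma^2/\sqrt{\det\Sigma}.
\]
\end{proposition}

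\begin{proof}
Assumption (A.i) holds by construction. The mean kernel is bistochastic because $f'$ is a probability distribution and $\pi$ is stationary. Formula \eqref{convex} also holds for products of consecutive kernels. Together with \eqref{llt} this gives (A.ii), with an error of order $\theta+K/\sqrt h$.

For (A.iii) fix $p\ge2$. Let $a$ be a state at time $0$ and let $t\in[h-K,h)$. The variable $\tilde B(a,b)-\E B(a,b)$, with $b$ on level $t$, is the average over the first layer of $\sum_k\partial_kB(a,b)$. The sum runs over $2K\le k<h-2K$, and these levels are at distance at least $K$ from both ends. By Plancherel's identity, Burkholder's inequality and \eqref{Vvar},
\[
\bigl\||(\tilde B-\E B)(a,(t,\cdot))|_2\bigr\|_p^2
\lesssim e^{-cK}+\sum_k\frac1k\Bigl(\frac{\theta^2}{t-k}+\frac1{(t-k)^2}\Bigr)\lesssim\frac{\theta^2\log h}{h}.
\]
The total mass of $B$ is bounded in $L^{2p}$. Interpolating with \eqref{trunc}, we may replace $B$ by $B'$. By \eqref{convex}, the centered kernel $\sN=\sK_0-\E\sK_0$ therefore satisfies
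\begin{equation}\label{HS}
\bigl\|\,\|\sN(x,\cdot)\|_{L^2(\R^2)}\bigr\|_p\le\theta^{1-o(1)}\qquad\text{uniformly in }x .
\end{equation}

To localize, classify paths by their largest distance $R$, rounded up to an integer, from the line of slope $u'$ through their starting point. Distances are measured in the rescaled coordinates. Let $R_0=\lceil(\log\theta^{-1})^{3/4}\rceil$. Interpolate \eqref{tube} with the $L^{2p}$ bound on the total mass, and use $|\cdot|_2\le|\cdot|_1$. For every $A'$ and small $\theta$, this shows that
\begin{equation}\label{far}
\text{the paths in class $R>R_0$ contribute at most $\theta^{A'}e^{-A'R}$ to the norm in \eqref{HS}.}
\end{equation}

Now expand $\E\sN^{\otimes p}$, $p=2,3,4$, according to these classes, treating all $R\le R_0$ as one class. Consider a term in which the largest class is $R$. It vanishes unless all displacements are $O(R)$. By independence, it also vanishes unless each starting point is within $O(R)$ of another one. Between products of unit squares, its operator norm is at most the product of the $L^p$ norms of the local Hilbert--Schmidt norms of its factors. The weights in the norms of Appendix \ref{RG} cost a factor $e^{CR}$, and $e^{CR_0}=\theta^{-o(1)}$. The Schur test, \eqref{HS} and \eqref{far} give $\e_0\le\theta^{2-o(1)}$ and $r_0\le\theta^{3-o(1)}$.

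Finally, $g_0=\sn F^2/(h\sqrt{\det\Sigma})$, where $F(x)$ is the total mass of \eqref{kernel} started from $(r,x)$ and averaged over $r$ with respect to $\pi$. The field $F$ is a convex combination of the fields $\mu'\sum_y\tilde B'((r,x),(t,y))$. By \eqref{trunc} and the localization above, the primes can be removed at a negligible cost in the seminorm.

Lemma \ref{noise} then applies to the increment of $F$ at each level $k$ between the two layers. Averaging over the first layer is a contraction for the seminorm. It changes $\Xi_k$ by $o(1)$ when $k-2K\to\infty$, because $\Xi_k$ is a limit of fields that depend on boundedly many levels. So all but $o(h)$ of the increments have squared seminorm $(1+o(1))\theta^2\gamma^2$, and the others have squared seminorm $O(\theta^2)$. The increments are orthogonal, so $\sn F^2=(1+o(1))\theta^2\gamma^2h$.
\end{proof}

\section{Removal of the layers and conclusion}\label{final}

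Fix a large $M$ as in Appendix \ref{RG}. By Proposition \ref{isflow}, Corollary \ref{traj} applies to the flow $(\sK_j)$. Let $k_*$ be the index it provides, and define
\[
n_*=hM^{k_*},\qquad \xi(\theta)=n_*\exp\bigl(-\mathsf v^{-1}(g_{k_*})\bigr).
\]
Then $\xi\asymp n_*$ and
\begin{equation}\label{xiM}
\theta^2\log\xi(\theta)=\frac{4\pi\sqrt{\det\Sigma}}{\gamma^2}\Bigl(1+O\Bigl(\frac1{\log M}\Bigr)+o(1)\Bigr).
\end{equation}
In this section all level differences are at most a fixed multiple of $n_*$. The constant $C$ in an expression $\theta^{-C}$ does not depend on $A$.

\begin{lemma}\label{blanked}
Let $B^\circ(x,y)$ be $B'((s,x),(t,y))$ averaged over a set of levels. Assume that this set contains all layers between $s$ and $t$ that are at distance at least $3h$ from both. Then
\[
\sum_y\E B^\circ(x,y)^2\le\frac{\theta^{-C}}{t-s+1},\qquad
\E\Bigl(\sum_yB^\circ(x,y)\Bigr)^2+\E\Bigl(\sum_xB^\circ(x,y)\Bigr)^2\le\theta^{-C}.
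\]
\end{lemma}

\begin{proof}
By Jensen's inequality we may assume that only the stated layers are averaged. If $t-s\le10h$, the bounds are in Section \ref{overlap}. Otherwise split the path at its states in the first and last of these layers. This writes $hB^\circ(x,y)=\langle A_1,\sK_JA_2\rangle$ with three independent factors. The functions $A_1$ and $A_2$ on $\R^2$ are the weights of the two end stretches, each $O(h)$ levels long. Let $q_1,q_2\in\R^2$ be the rescaled positions of $x$ and $y$. Proposition \ref{over}, translation invariance and \eqref{far} give
\[
\E\int e^{2|q-q_i|}A_i(q)^2\,dq\le\theta^{-1},\qquad i=1,2.
\]

We have $h^2\E B^\circ(x,y)^2=\langle\E A_1^{\otimes2},\sM_J\E A_2^{\otimes2}\rangle$. Split $J$ into halves, and apply Lemma \ref{smooth} with $i=0$ to each half, in its dual form. By Corollary \ref{traj} the factor $\Theta_0$ in that lemma is at most $\theta^{-C}$. So at the midpoint we get two functions on $\R^4$, each of $L^2$ norm at most $\theta^{-C}/|J|$. This bound holds even with a weight that grows exponentially on the scale $\sqrt{|J|}$ away from $(q_i,q_i)$. Therefore
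\[
\E B^\circ(x,y)^2\le\theta^{-C}(t-s)^{-2}\exp\bigl(-c|y-x-(t-s)u'|/\sqrt{t-s}\bigr).
\]
Sum this bound, using Minkowski's inequality for the last two estimates.
\end{proof}

\begin{proposition}\label{remove}
Let $A$ be large, and let $h^2\le n\lesssim n_*$. Then $Z^{\theta,n}_{s,t}(\varphi,\chi)$ differs by $o(1)$ in $L^1$ from the corresponding quantity \eqref{flowZ} for the flow $(\sK_j)$ on the time scale $n/h$.
\end{proposition}

\begin{proof}
By linearity assume $\varphi,\chi\ge0$. By \eqref{trunc} we may replace $Q$ by $Q'$. Denote the initial and final levels again by $s$ and $t$. Let $\varphi_n$ be the rescaled test function on $\Z^2$, so that $|\varphi_n|_2^2\lesssim n$. For a site $b$ put $a(b)=\sum_x\varphi_n(x)Q'((s,x),b)$, with $a(s,x)=\varphi_n(x)$. Let $\mathcal X(k)=\sum_y\E a(k,y)^2$.

\emph{Step 1: the cost of averaging.} Let $Z$ be a nonnegative linear combination of the variables $a(k,y)$, for one level $k$. Let $\mathcal S_1<\mathcal S_2<\cdots$ be finitely many disjoint intervals of levels. Let $Z_i$ be the average of $Z$ over the environment in $\bigcup_{j>i}\mathcal S_j$. The differences $Z_i-Z_{i-1}$ are orthogonal.

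Resampling one site $c$ affects only the paths that visit $c$. Let $Z_{i,c}$ be their contribution to $Z_i$. The Efron--Stein inequality gives $\E(Z_i-Z_{i-1})^2\le\sum_c\E Z_{i,c}^2$, where $c$ runs over the sites with level in $\mathcal S_i$. A path that visits $c$ does so in a piece from some $b$ to some $b'$, with $|b-c|_\infty\le K$ and $|b'-b|_\infty\le K$. The weights before, in and after this piece are independent, and the middle one is bounded in $L^2$. Hence
\begin{equation}\label{ES}
\E(Z-Z_0)^2\lesssim K^9\sum_i\sum_{b,b'}\E a(b)^2\;\E\beta_i(b')^2 .
\end{equation}
Here $b$ has level within $K$ of $\mathcal S_i$, and $|b'-b|_\infty\le K$. The factor $\beta_i(b')$ is the weight of the continuation from $b'$, averaged over $\bigcup_{j>i}\mathcal S_j$.

\emph{Step 2: $\mathcal X(k)\le\theta^{-C}n$.} Apply \eqref{ES} to $Z=a(k,y)$ and sum over $y$. Take for the $\mathcal S_i$ the layers below $k$ that are at distance at least $3h$ from $k$ and that the paths can reach. By \eqref{schur} and Lemma \ref{blanked}, the averaged terms contribute at most $\theta^{-C}n$. The first piece of the path causes no difficulty here, since it is independent of the rest and $\sum_b\|I^0(a,b)\|_2\lesssim1$.

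By the first bound of Lemma \ref{blanked}, and because $\log n\lesssim\theta^{-2}$,
\[
\mathcal X(k)\le\theta^{-C}n+\theta^{-C}\sum_{3\le j\lesssim n}\frac1{jh}\,\max_{k'<k}\mathcal X(k')
\le\theta^{-C}n+\frac{\theta^{-C}}{h}\max_{k'<k}\mathcal X(k').
\]
Choose $A$ so that the last coefficient is at most $1/2$, and use induction on $k$.

\emph{Step 3: averaging the layers.} Now let $Z$ be $Z^{\theta,n}_{s,t}(\varphi,\chi)$ with $Q'$ in place of $Q$. Let $j_0$ be the first index with $j_0h\ge s+h$, and let $j_1$ be the last with $j_1h\le t-h$. Average over the levels in $[s-K,\,j_0h+2K)$, the levels in $[j_1h-2K,\,t]$, and all layers in between. These make up $O(Kn/h+h)$ levels. By \eqref{ES}, Step 2 and Lemma \ref{blanked},
\[
\E(Z-Z_0)^2\le n^{-2}\,(Kn/h+h)\,\theta^{-C}n\le\theta^{-C}(1/h+h/n).
\]
This tends to zero if $A$ is large.

The variable $Z_0$ is the product $\sK_{j_0}\cdots\sK_{j_1-1}$ tested against two deterministic functions. By \eqref{llt}, and since $h\ll n$, these are $\mu'\varphi+o(1)$ and $\chi/\mu'+o(1)$ on the macroscopic scale. The errors are uniform and have bounded support. The bound on the mean kernel in (A.ii) shows that they contribute $o(1)$ in $L^1$. The displacement of the end times by $O(h)$ levels is covered by the last assertion of Theorem \ref{compare}.
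\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Pass to a subsequence along which $g_{k_*}$ converges, say to $\mathsf v(\alpha')$. Take the polymer of Theorem \ref{CSZ} with parameter $\alpha'$ and $N=2T_0M^k$, where $k\to\infty$. Group its steps into blocks of $2T_0$, and spread each site over its lattice cell. If $T_0\to\infty$ slowly enough compared with $\beta\to0$, this is a flow with $\eta\to0$. Whether the weights at an end time are included makes a difference that vanishes in $L^2$.

The polymer has $g_k\to\mathsf v(\alpha')\le2g_*$. Its $g_j$ is nondecreasing in $j$, by the remark after Theorem \ref{CSZ}, so $k$ is admissible. Theorems \ref{compare} and \ref{CSZ} now show that $(\sK_j)$, on the time scale $M^{k_*}$, converges to $\cZ^{\alpha'}$. If $n/\xi(\theta)\to e^\alpha$, then $n/n_*\to e^{\alpha-\alpha'}$. By Proposition \ref{remove} and the scaling relation, $Z^{\theta,n}$ converges to $\cZ^\alpha$. This limit does not depend on the subsequence.

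(b) Pass to a subsequence along which $\theta^2\log n$ either tends to zero or stays away from zero. In the first case write $\chi$ as a Fourier integral. By \eqref{Vvar} the variance of $Z^{\theta,n}_{s,t}(\varphi,\chi)$ is $O((\theta^2+n^{-1})\log n)$, and its mean converges by the local limit theorem. In the second case use Proposition \ref{remove}, the last assertion of Corollary \ref{traj}, and Theorem \ref{compare}(b).

It remains to prove \eqref{xi}. Statements (a) and (b) hold for the scale constructed from each large $M$. Since $\cZ^0$ is not deterministic, the scales obtained from two values of $M$ have a ratio bounded away from $0$ and $\infty$. So \eqref{xiM} holds for one fixed $\xi$ and every large $M$. Let $M\to\infty$.
\end{proof}

\appendix

\section{Renormalization of products of random kernels}\label{RG}

Nothing in this appendix is specific to RWRE. Let $\sK_j$, $j\in\Z$, be independent nonnegative random kernels on $\R^2$. For an interval $J$ of integers let $\sK_J$ be their ordered product, and put $\sP_J=\E\sK_J$ and $\sN_J=\sK_J-\sP_J$. For $p\le4$ define operators on $L^2((\R^2)^p)$ by
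\[
\sM_J=\E\sK_J^{\otimes p},\qquad \sC_J=\E\sN_J^{\otimes2},\qquad
\sM_J=\sP_J^{\otimes p}+\sum_{a<b}\sC_J^{ab}\otimes\sP_J^{\otimes(p-2)}+\sR_J .
\]
Here $\sC^{ab}$ acts on the variables $x_a$ and $x_b$. The last identity defines $\sR_J$ for $p=3,4$. By independence, $\sM_J$ is multiplicative in $J$.

Let $\cD_1$ be the diagonal for $p=2$. For $p=3,4$ let $\cD_2$ be the set where $x_a=x_b$ holds for at least two different pairs. Thus $\cD_c$ has codimension $2c$. Write $\sd$ for the distance to a set $\cD$. For an operator $X$ and a length $\ell$ define
\[
\|X\|_\ell=\sup_f\|e^fXe^{-f}\|,\qquad \|X\|_{\ell,\cD}=\sup_f\|e^{f+\sd/\ell}Xe^{-f+\sd/\ell}\| .
\]
The suprema are over functions with Lipschitz constant at most $1/\ell$, and $\|\cdot\|$ is the $L^2$ operator norm. For $p=2$ let $\mass(X)=\lim|\Lambda|^{-1}\langle\one_\Lambda\otimes1,X1\rangle$, as the square $\Lambda$ increases to $\R^2$.

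Fix a large integer $M$. For $|J|=M^k$ put
\[
\e_k=\|\sC_J\|_{\sqrt{|J|},\cD_1},\qquad r_k=\max_{p=3,4}\|\sR_J\|_{\sqrt{|J|},\cD_2},\qquad g_k=\mass(\sC_J)/|J| .
\]
These quantities are invariant under diffusive rescaling. The number $g_k$ is a variance per unit area and unit time, and $0\le g_k\lesssim\e_k$. We call $(\sK_j)$ a \emph{flow with parameter} $\eta\in(0,1)$ if the following three assumptions hold.

\smallskip
(A.i) The sequence $(\sK_{j+1})$ has the law of a spatial translate of $(\sK_j)$. This law is invariant under a lattice of translations whose cell has diameter at most $\eta^2$.

(A.ii) Each $\sP_J$ is bistochastic, and
\[
|\sP_J-G_{|J|}|(x,y)\le\eta\,|J|^{-1}e^{-10|x-y|/\sqrt{|J|}} .
\]

(A.iii) $\e_0+r_0\le\eta$.

\begin{lemma}\label{step}
There is an absolute constant $C_0$, and for each large $M$ there is $\e_*>0$, such that the following holds. If $\eta,\e_k,r_k\le\e_*$, then
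\begin{equation}\label{rec}
\e_{k+1}\le C_0g_k+\frac{\e_k}4,\qquad
\Bigl|g_{k+1}-g_k-\frac{\log M}{4\pi}g_k^2\Bigr|\le C_0\e_k^2,\qquad
r_{k+1}\le\frac{r_k}4+C_M\e_k^2 .
\end{equation}
Consider two such flows, each rescaled so that its current blocks have unit length. Let $D$ be the supremum over blocks of $\|\sC_J-\sC'_J\|_{1,\cD_1}$, and let $d=|g-g'|$. Let $D^+$ and $d^+$ be the same quantities one scale higher. Then
\begin{equation}\label{diff}
D^+\le C_0d+D/4+C_M\eta,\qquad |d^+-d|\le C_M(\e_*D+\eta).
\end{equation}
\end{lemma}

\begin{proof}
Rescale so that blocks of length $M^k$ have length one. Expand the product of $M$ consecutive operators $\sM$.

\emph{Nonlinear terms.} The weights at the new scale have Lipschitz constant $O(M^{-1/2})$. They can therefore be moved through each factor by conjugation. Tensor products are handled one factor at a time, with the other variables frozen. So a term of the expansion is bounded in the new norm by $C_M$ times the product of the old norms of its factors.

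This includes the localization weight for $\cD_1$ if the term contains a factor $\sC$. It includes the weight for $\cD_2$ if the term contains a factor $\sR$, or two factors $\sC^{ab}$ with different pairs. In the last case, the distance to $\cD_2$ is bounded by a constant times the sum of the distances to the two diagonals.

The terms in which only one pair occurs add up to the new $\sC^{ab}\otimes\sP^{\otimes(p-2)}$. Now replace $\sP$ by $G$ using (A.ii), and put
\[
\mathcal L(X)=\sum_{j=0}^{M-1}G_j^{\otimes p}\,X_j\,G_{M-1-j}^{\otimes p}.
\]
The new $\sC$ is $\mathcal L(\sC)$ up to an error $C_M(\eta+\e_k)\e_k$. The new $\sR$ is $\mathcal L(\sR)$ up to an error $C_M((\eta+\e_k+r_k)r_k+\e_k^2)$.

\emph{The linear map.} Assume $\|X_j\|_{1,\cD_c}\le1$ for all $j$. For $j\le M$, conjugating $G_j^{\otimes p}$ by a weight with Lipschitz constant $O(M^{-1/2})$ gives a kernel bounded by $CG_{2j}^{\otimes p}$. The Schur test gives $\|G_{2j}^{\otimes p}e^{-\sd/2}\|\lesssim(j+1)^{-c/2}$. Hence
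\begin{equation}\label{power}
\|\mathcal L(X)\|_{\sqrt M/2,\cD_c}\lesssim\sum_{j<M}(j+1)^{-c/2}(M-j)^{-c/2}.
\end{equation}
For $c=2$ this is $O(M^{-1}\log M)$, which proves the bound on $r_{k+1}$. For $c=1$ it is $O(1)$, and we need a finer estimate.

Let $[X]$ be the supremum of $|\langle\one_S\otimes1,X_j1\rangle|$ over $j$ and over unit squares $S$. Take $F,H$ of unit norm in $L^2(\R^4)$, and write $F_j=G_j^{\otimes2}F$ and $H_{j'}=G_{j'}^{\otimes2}H$, where $j'=M-1-j$. Split $\langle F_j,X_jH_{j'}\rangle$ according to the unit square $S$ that contains $x_1$. In each part, freeze both functions at a point $q_S$ of the diagonal above $S$. The weighted norm of $X_j$ confines all variables to an exponentially decaying neighborhood of $q_S$.

For $j\ge1$, the weighted suprema of $F_j$ around the points $q_S$ have $\ell^2$ norm $O(j^{-1/2})$ as functions of $S$. Those of $\nabla F_j$ have $\ell^2$ norm $O(j^{-1})$. Therefore, for $j,j'\ge1$,
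\[
|\langle F_j,X_jH_{j'}\rangle|\lesssim(jj')^{-1/2}\bigl([X]+j^{-1/2}+j'^{-1/2}\bigr).
\]
The two extreme terms are $O(M^{-1/2})$. So $\|\mathcal L(X)\|\lesssim[X]+M^{-1/2}\log M$. Interpolate between this and \eqref{power} by the three lines theorem in the exponent of the weights. For large $M$ we get
\[
\|\mathcal L(X)\|_{\sqrt M,\cD_1}\le C\bigl([X]+M^{-1/2}\log M\bigr)^{1/2}\le C_0[X]+\tfrac18 .
\]
By (A.i), a unit square differs from a union of lattice cells by a set of area $O(\eta^2)$. Hence $\langle\one_S\otimes1,\sC1\rangle=g_k+O(\eta\e_k)$. This proves the bound on $\e_{k+1}$. The same argument applied to $X=\sC-\sC'$ proves the first bound in \eqref{diff}, because the nonlinear terms are multilinear in the factors.

\emph{The mass.} Since $\sP$ is bistochastic, each of the $M$ linear terms has mass exactly $g_k$. The masses of the other terms are multilinear, which gives the second bound in \eqref{diff}. Consider a term with two factors $\sC$ separated by a time $t\ge1$. Freezing the heat kernel as above, its mass is
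\[
g_k^2\int G_t(0,y)^2\,dy+O(\e_k^2t^{-3/2})+O_M(\eta\e_k^2),\qquad\text{where }\int G_t(0,y)^2\,dy=\frac1{4\pi t}.
\]
There are $M-1-t$ such terms. Terms with two adjacent factors have mass $O(\e_k^2)$, and terms with more factors have mass $O_M(\e_k^3)$. Sum and divide by $M$.
\end{proof}

We decrease $\e_*$ below whenever necessary. Put $g_*=\e_*/(6C_0)$. Call $k$ \emph{admissible} if $g_j\le3g_*$ for all $j\le k$. If $\eta\le\e_*$ and $k$ is admissible, then \eqref{rec} gives $\e_j,r_j\le\e_*$ for all $j\le k$.

\begin{corollary}\label{traj}
Consider flows with $\eta\to0$, $g_0>0$ and $\e_0^2=o(g_0)$. Then $k_*=\min\{k:g_k\ge g_*\}$ is finite and admissible, and $g_{k_*}\le2g_*$. Moreover
\[
k_*\log M=\frac{4\pi}{g_0}\Bigl(1+O\Bigl(\frac1{\log M}\Bigr)+o(1)\Bigr),\qquad
\sum_{j\le k_*}(\e_j+r_j)\le C_M\log\frac1{g_0}.
\]
Finally, $\e_k\to0$ whenever $k_*-k\to\infty$.
\end{corollary}

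\begin{proof}
By \eqref{rec}, within $O(\log(1/g_0))$ steps we reach $\e_k\le2C_0g_k$. During these steps $g_k=(1+o(1))g_0$. For large $M$ the inequality $\e_k\le2C_0g_k$ then persists, the sequence $g_k$ increases, and
\[
\frac1{g_{k+1}}=\frac1{g_k}-\frac{\log M}{4\pi}+O(1).
\]
All the claims follow.
\end{proof}

The next lemma says that the moments are almost bounded on small scales. For $q\in(\R^2)^p$ let $N_\ell^q(F)=\ell^{-p}\|e^{-|\cdot-q|/\ell}F\|_{L^2}$.

\begin{lemma}\label{smooth}
Let $k$ be admissible and $i\le k$. Let $|J|\le LM^k$ be a multiple of $M^i$. Put $\Theta_i=\exp\bigl(C_M\sum_{j=i}^k(\e_j+r_j)\bigr)$. Then for $p\le4$ and all $q$,
\[
\|\sM_J\|\le C_{M,L}\Theta_i,\qquad
N^q_{M^{i/2}}(\sM_JF)\le C_{M,L}\,\Theta_i\,N^q_{(M^i+|J|)^{1/2}}(F).
\]
The same bounds hold for the transpose of $\sM_J$.
\end{lemma}

\begin{proof}
Write $|J|/M^i$ in base $M$ with digits in $\{1,\dots,M\}$. This divides $J$, from left to right, into blocks $J_1,\dots,J_m$ whose lengths are nondecreasing powers of $M$. There are between $1$ and $M$ blocks of each length that occurs. Blocks longer than $M^k$ are cut into a bounded number of blocks of length $M^k$. Let $e_b=\|\sM_{J_b}-\sP_{J_b}^{\otimes p}\|_{\sqrt{|J_b|}}$. Then $e_b\lesssim\e_j+r_j$ when $|J_b|=M^j$. Since $\sP$ is a contraction, the first bound follows.

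Put $\ell_a^2=M^i+|J_1|+\dots+|J_a|$ and $v_a=N^q_{\ell_a}(\sM_{J_{a+1}}\cdots\sM_{J_m}F)$. Expand the product according to the first block $J_b$ in which $\sM-\sP^{\otimes p}$ is chosen. The preceding factors form a single kernel $\sP_I^{\otimes p}$. Either $I$ is empty and $\ell_b\le C_{M,L}\ell_a$, or $\ell_b^2/C_{M,L}\le|I|\le\ell_b^2$. In both cases (A.ii) gives $N^q_{\ell_a}(\sP_I^{\otimes p}H)\le C\,N^q_{\ell_b}(H)$. The constant depends only on $M$, except for the boundedly many blocks of length $M^k$. Therefore
\[
v_a\le C\Bigl(v_m+\sum_{b>a}e_bv_b\Bigr),
\]
and Gronwall's lemma completes the proof. The assumptions are symmetric under transposition.
\end{proof}

For a time scale $n$ define
\begin{equation}\label{flowZ}
\mathsf Z^n_{s,t}(\varphi,\chi)=\frac1n\iint\varphi(x/\sqrt n)\,\sK_{[ns,nt)}(x,y)\,\chi(y/\sqrt n)\,dx\,dy .
\end{equation}

\begin{theorem}\label{compare}
Consider sequences of flows with $\eta\to0$ and admissible indices $k\to\infty$. Let $n=M^k$.
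\begin{enumerate}
\item[(a)] Suppose that for two such sequences $g_k$ has the same limit. If the finite-dimensional distributions of $\mathsf Z^n$ converge for one sequence, they converge to the same limit for the other.
\item[(b)] If $\e_{k-l}\to0$ for each fixed $l\ge0$, then $\mathsf Z^n_{s,t}(\varphi,\chi)$ converges in probability to $\iint\varphi G_{t-s}\chi$.
\end{enumerate}
Furthermore, $\mathsf Z^n_{s,t}(\varphi,\chi)$ is asymptotically equicontinuous in $L^1$, as a function of $s$, $t$ and of dilations of the test functions.
\end{theorem}

\begin{proof}
Rescale so that $n$ becomes $1$. Decrease $\e_*$ so that $\Theta_i\lesssim\delta^{-1/100}$, where $\delta=M^{i-k}$.

\emph{Step 1: one block.} Let $\sN$ be the centered kernel of a block of length $\delta$. Let $a=\varphi\sK_{J}$ and $b=\sK_{J'}\chi$, where $J$ precedes the block and $J'$ follows it. We assume that $|J|$ and $|J'|$ are multiples of $\delta$. The three factors are independent and may come from different flows.

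By Lemma \ref{smooth}, $N^q_{\sqrt\delta}(\E a^{\otimes p})\lesssim\delta^{-1/100}e^{-c|q|}$, and the same holds for $b$. Sum over cubes of side $\sqrt\delta$. Since $\cD_c$ has codimension $2c$,
\[
\bigl\|e^{-\sd/\sqrt\delta}\,\E a^{\otimes p}\bigr\|_{L^2}\lesssim\delta^{c/2-1/100}.
\]
The operator $\E\sN^{\otimes4}$ equals $\sR$ for $p=4$ minus four terms of the form $\sR\otimes\sP$ with $p=3$. So its norm localized at $\cD_2$ is bounded. It follows that
\begin{equation}\label{block}
\E\langle a,\sN b\rangle^2\lesssim\e_i\,\delta^{0.98},\qquad \E\langle a,\sN b\rangle^4\lesssim\delta^{1.98}.
\end{equation}

\emph{Step 2: rounding the times.} Appending a block of length $\delta$ at the right end changes $\mathsf Z^n$ by $\langle a,\sN\chi\rangle+\langle a,(\sP-1)\chi\rangle$. By (A.ii), $\|(\sP-1)\chi\|_{L^2}\lesssim\sqrt\delta$. By \eqref{block} and the bound on $\|\sM_J\|$, the change is $O(\delta^{0.49})$ in $L^2$. The same holds at the left end.

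Move both end times to the grid of mesh $\delta$ one base-$M$ digit at a time, starting with the smallest digit. At each stage the length of the interval is a multiple of the current block length. So the total change is $O(\delta^{0.49})$. This gives equicontinuity in time. Continuity in the test functions follows from (A.ii).

From now on the times lie on a fixed grid of mesh $\delta$. We let $\delta\to0$ after taking the limit along the sequence. The martingale decomposition over blocks and \eqref{block} prove (b).

\emph{Step 3: the covariances agree.} Let $D_l$ and $d_l$ be the upper limits, along the sequence, of the quantities $D$ and $d$ of Lemma \ref{step} at the scale $M^{-l}$. Then $D_l\le2\e_*$, and $d_0=0$ by assumption. By \eqref{diff},
\[
D_{l-1}\le C_0d_l+D_l/4,\qquad d_l\le d_{l-1}+C_M\e_*D_l .
\]
Let $x=\sup_l2^{-l}D_l$, which is finite. Then $d_l\le2C_M\e_*2^lx$. Consequently $x\le(4C_0C_M\e_*+\frac12)x$. For small $\e_*$ this forces $x=0$.

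\emph{Step 4: exchanging the blocks.} Let $F$ be a bounded function of finitely many variables $\mathsf Z^n$, with three bounded derivatives. Replace the blocks of one flow by those of the other, one at a time and in order. Each variable that involves the current block has the form $\langle a,\sP b\rangle+\langle a,\sN b\rangle$, with $a$ and $b$ as in Step 1. By (A.ii), replacing $\sP$ by $G_\delta$ costs $O(\eta)$ in $L^1$. Now expand $F$ to second order in the variables $\langle a,\sN b\rangle$.

The first-order terms have mean zero. For the second-order terms let $X=\sC-\sC'$. The two flows differ by terms bounded by $C\,\E|\langle a\otimes\bar a,X(b\otimes\bar b)\rangle|$, where the bars refer to a second of the variables. The square of this expectation is at most
\[
\bigl\langle\E(a\otimes\bar a)^{\otimes2},\,(X\otimes X)\,\E(b\otimes\bar b)^{\otimes2}\bigr\rangle\le C_\delta\|X\|^2 .
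\]
Here we used that these mixed moments arise from the test functions by applying operators $\sM_J$ with $p\le4$. By Step 3 the bound tends to zero.

By \eqref{block} and the Schwarz inequality, the third-order remainder is $O(\delta^{1.48})$. There are $O(1/\delta)$ blocks. So the upper limit of the difference between the two expectations of $F$ is $O(\delta^{0.48})$. Let $\delta\to0$.
\end{proof}

\section{Positivity of the noise strength}\label{positive}

We show that Hypothesis (N) implies $\gamma>0$. Take $\theta=0$ and $n$ large, and put $L=\lceil\log^2n\rceil$. Call a random variable \emph{negligible} if each of its moments is $O(n^{-A})$ for every $A$. Let
\[
\chi(a)=E_a^\w[X_{T_n}\cdot w],\qquad F=\sum_{x\in\Lambda}\chi(0,x),
\]
where $\Lambda$ is a square of side $n^{10}$. By \eqref{Vn} and \eqref{tube}, $\Var F=|\Lambda|(\gamma^2n+O(n^{3/4}))$. It therefore suffices to prove
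\begin{equation}\label{lower}
\Var F\ge|\Lambda|\,n\,L^{-C}.
\end{equation}

Fix a site $c=(k,y)$ with $n/3\le k\le2n/3$ and with $y$ at distance at least $n^2$ from $\Lambda^c$. Let $p$ be an independent copy of $\w_c$. Primes now refer to the environment in which $p$ replaces $\w_c$. Let $H$ be the sum over $x\in\Lambda$ of the probabilities of visiting $c$ before $T_n$ from $(0,x)$. Let $q$ be the probability, in the new environment, that the walk from $c$ does not return to $c$ before $T_n$. Put $J=\chi'(c)-\chi(c)$. The Markov property gives
\[
F'-F=HJ,\qquad \Gamma:=\sum_zp_z\chi(c+z)-\chi(c)=qJ .
\]

Let $\mathcal G$ be generated by $p$ and $\cF_{k+L}$. Put $\bar J=\E[J|\mathcal G]$ and $\bar\Gamma=\E[\Gamma|\mathcal G]$. The probability of backtracking $L$ levels is negligible. So $H$ and $q$ are $\mathcal G$-measurable up to negligible errors. In particular $|\bar\Gamma|\le|\bar J|$ up to a negligible error.

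To compute $\bar J$ and $\bar\Gamma$, stop the walk at its first regeneration level $\ge k+L$, as in Lemma \ref{local}. The stopped path has diameter $O(L)$ apart from a negligible probability. So $\bar J$ differs negligibly from a function $J^\circ$ of $p$ and of the sites within distance $CL$ of $c$. With $\sigma=\operatorname{sign}J^\circ$ we get, for every $A$,
\begin{equation}\label{sign}
\E[\sigma(F'-F)]\ge\E[H|\bar\Gamma|]-O(n^{-A}).
\end{equation}

Let $r=\lceil C_1\log L\rceil$ and $\rho=\sum_{x\in\Lambda}Q_{0,k-r}(x,y)$. Ellipticity gives $H\ge\kappa^r\rho$. Also $\E\rho\to1$, and $\E\rho^2\lesssim1$ by \eqref{rho}. In the representation of $\bar\Gamma$, discard the paths that go below level $k-r$. This changes $\bar\Gamma$ by $O(Le^{-cr})$ in $L^2$, which is $o(1)$ if $C_1$ is large. What remains is independent of $\rho$.

Let $\varsigma(p)$ be the sign of $\sum_zp_z\,z\cdot w$. Then
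\[
\E[\rho|\bar\Gamma|]\ge\E[\rho\,\varsigma\,\bar\Gamma]=\E[\varsigma\,\Gamma]+o(1).
\]
The vector $p$ is independent of $\chi$. By the remark after \eqref{first}, $\E\chi(a)-a\cdot w$ converges to a constant as the distance from $a$ to level $n$ grows. Hence $\E[\varsigma\,\Gamma]\to\E|\sum_zp_z\,z\cdot w|$, and this is positive by (N). So the left side of \eqref{sign} is at least $L^{-C}$.

Let $\sigma^*$ be $\sigma$ with $p$ and $\w_c$ interchanged, and put $\phi_c=\E[\sigma^*-\sigma\,|\,\w]$. By symmetry, $\E[\sigma(F'-F)]=\E[F\phi_c]$. The function $\phi_c$ has mean zero, is bounded by $2$, and depends only on sites within distance $CL$ of $c$. Choose at least $|\Lambda|\,n/(CL)^3$ sites $c$ as above for which these neighborhoods are disjoint. The corresponding $\phi_c$ are independent, and Bessel's inequality gives \eqref{lower}. \qed

\end{document}
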